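# Strichartz estimates for quadratic manifolds via Newton polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach to every quadratic manifold a rational number, its height, which is read off from Newton polyhedra. We prove that it is the sharp threshold for mixed-norm $L^2$ extension (Strichartz) estimates, in every dimension and codimension and with no curvature hypothesis. Specifically:

1. The infimum of $a(\frac12-\frac1b)$ over all valid $L^2\to L^a_tL^b_x$ estimates equals the height.
2. The height determines the Stein–Tomas exponent of the $J$-fold direct sum up to $O(J^{-2})$.
3. The exact growth of the local $L^2\to L^q$ norm, for $2\le q\le 2+2/n$, is given by the noncommutative rank.

For well-curved manifolds we also halve the gap between the classical Stein–Tomas exponent and the expected one.

## 1. Introduction

Throughout, $Q=(Q_1,\dots,Q_k)$ is a tuple of linearly independent real symmetric $n\times n$ matrices. We write $Q_t=\sum t_jQ_j$, and we set $r=\min_{t\neq0}\operatorname{rank}Q_t\geq1$.

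### 1.1. Earlier techniques for $L^2$ estimates in higher codimension

The extension operator of the quadratic manifold defined by $Q$ is
$$Ef(x,t)=\int_{\mathbb R^n}e^{2\pi i x\cdot\xi+\pi i\langle Q_t\xi,\xi\rangle}f(\xi)\,d\xi .$$
We consider the estimates
$$\|Ef\|_{L^a_t(\mathbb R^k;\,L^b_x(\mathbb R^n))}\lesssim\|f\|_2,\qquad \operatorname{supp}f\subset\mathbb B, \tag{1.1}$$
where $\mathbb B$ is the unit ball, $2\le a<\infty$ and $2<b<\infty$. We call $a(\frac12-\frac1b)$ the *index* of (1.1). It is unchanged by interpolation with conservation of mass, and a smaller index expresses faster dispersion. The case $a=b$ is the Stein–Tomas problem.

For $k=1$ the theory is classical; see [To, St, KT]. For general $k$, Fourier decay gives (1.1) for $a=b>2+4k/r$; see [Gr]. This sees only the worst direction $t$. Sharper results were obtained by Christ [Ch] for $k=2$, and by Mockenhaupt [Mo] when suitable negative powers of $|\det Q_t|$ are integrable on the sphere. Such a condition is never met if $\det Q_t$ vanishes identically. For general tuples, sharp decoupling inequalities are known [GOZZ], as are various $L^p$ restriction estimates [GGO].

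Gressman [G1] showed that the natural affine-invariant curvature condition is semistability of $Q$ under $\mathrm{SL}_n\times\mathrm{SL}_k$. Such tuples are called *well-curved*, and one expects them to satisfy (1.1) with $a=b=2+4k/n$. Semistability is known to govern the associated non-oscillatory Radon-like transforms; see [DMV, G3].

This leaves the question of whether Knapp's examples give the sharp index in (1.1) for an arbitrary tuple. To our knowledge this was open even for well-curved tuples. We answer it affirmatively.

### 1.2. Main objectives

In Section 2.1 we define the *height* $h=h(Q)$, the largest Newton distance of $Q_1\wedge\dots\wedge Q_k$ over all orthonormal coordinate systems. It is rational and satisfies $h\ge2k/n$, with equality exactly when $Q$ is well-curved. Call an integer $J\geq1$ *admissible* if $J\ge2nh$ or if $Q$ is well-curved.

**Theorem A (The sharp index).** *For every $Q$, the infimum of the indices of valid estimates* (1.1) *is $h$. More precisely:*

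1. *If* (1.1) *holds, then $a(\frac12-\frac1b)\ge h$.*
2. *If $J$ is admissible, then* (1.1) *holds whenever*
$$2<b\le2+\frac{2h}{J+1}\qquad\text{and}\qquad a\Big(\frac12-\frac1b\Big)>h\cdot\frac{J+n/r}{J+1}.$$

On the diagonal we have the following. Let $E_J$ be the extension operator of the tuple $(Q_j\oplus\dots\oplus Q_j)_{j\le k}$ on $(\mathbb R^n)^J$. Let $q_J$ be the infimum of those $q$ for which $E_J\colon L^2(\mathbb B^J)\to L^q(\mathbb R^{nJ+k})$ is bounded.

**Theorem B (Stein–Tomas exponents).** *For every admissible $J$,*
$$2+\frac{2h}{J}\ \le\ q_J\ \le\ 2+\frac{2h}{J}\cdot\frac{J+n/r}{J+1}.$$
*In particular, a well-curved tuple satisfies* (1.1) *for $a=b>2+\frac{2k}n+\frac{2k}r$.*

Both theorems come from one local estimate.

**Theorem C (Local estimate).** *Let $J$ be admissible and $q=2+\frac{2h}{J+1}$. For $R\geq1$ and $f$ supported in $\mathbb B^J$,*
$$\int_{|t|\le R}\|E_Jf(\cdot,t)\|_q^q\,dt\lesssim R^{n(q-2)/4}\|f\|_2^q .$$

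Near $q=2$, the local norms of $E$ can be determined completely. Let $\rho$ be the noncommutative rank of $Q$; see Section 2.2.

**Theorem D (Exact local growth).** *For every $Q$, every $2\le q\le2+\frac2n$ and all $R\geq1$,*
$$\|E\|_{L^2(\mathbb B)\to L^q(\mathbb R^n\times\{|t|\le R\})}\approx R^{\frac kq-\frac\rho2(\frac12-\frac1q)}.$$

We do not prove that the infimum in Theorem A is attained. Nor do we determine $q_1$ in general, so the expected exponent $2+4k/n$ for well-curved tuples is not reached here when $r<n$.

The proofs bound a solution by a transport density built from its Gaussian wave packet coefficients, and then apply Gressman's testing theorem [G2]. A single application loses a factor of two in the exponent. We recover almost all of this loss by treating the summands of a direct sum one at a time: the Gaussian that tests one summand becomes the window for the next.

Wave packet transforms with an evolving window appear in [KKI], and related amalgam-space estimates in [CN]. The opposite implication, from estimates for orthonormal systems to transport estimates, is the semiclassical limit used in [BHLNS].

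## 2. Quadratic manifolds: Algebraic aspects

**Conventions.** Implicit constants may depend on $Q$, $J$ and the exponents. We write $\|\cdot\|$ for the Hilbert–Schmidt norm on matrices and for the induced norms on exterior powers. The space of real symmetric $n\times n$ matrices is $\mathrm{Sym}_n$.

### 2.1. Newton polyhedra and the height

For $B\in \mathrm{GL}_n(\mathbb R)$, put
$$\omega(B)=B^TQ_1B\wedge\dots\wedge B^TQ_kB\in\Lambda^k\mathrm{Sym}_n .$$
The weight spaces of the diagonal torus in $\Lambda^k\mathrm{Sym}_n$ are mutually orthogonal. Hence, for $O\in \mathrm O(n)$ and $\lambda\in\mathbb R_{>0}^n$,
$$\|\omega(O\operatorname{diag}\lambda)\|^2=\sum_{m\in\mathbb N^n,\ |m|=2k}c_m(O)\lambda^{2m},\tag{2.1}$$
where the $c_m\ge0$ are continuous and do not all vanish at any $O$.

**Definition 2.1.** The *Newton polyhedron* of $Q$ in the coordinates $O$ is
$$\Gamma(O)=\operatorname{conv}\{m:c_m(O)\ne0\}+\mathbb R^n_{\ge0}.$$
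Its *Newton distance* is $d(O)=\min\{s:(s,\dots,s)\in\Gamma(O)\}$. The *height* of $Q$ is $h=\max_Od(O)$.

Only finitely many polyhedra occur, so $h$ is attained and rational. Since $|m|=2k$, we have $h\ge 2k/n$. The definition is modelled on the Hilbert–Mumford criterion and on the linear height of a function [IM].

**Lemma 2.2.** *The inequality $\|\omega(B)\|\gtrsim|\det B|^s$ holds for all $B$ with $\|B\|\le1$ if and only if $s\ge h$.*

By homogeneity, the bound $1$ may be replaced by any other constant.

*Proof.* Write $B=O\operatorname{diag}(\lambda)O'$ with $O,O'$ orthogonal and $0<\lambda_i\le1$. The factor $O'$ does not affect $\|\omega(B)\|$.

Suppose $s\ge h$, and fix $O_0$. The vector $(s,\dots,s)$ dominates a convex combination of the exponents with $c_m(O_0)\neq0$. Thus $|\det B|^s\le\max\lambda^m$, the maximum being over these exponents. The corresponding $c_m$ are bounded below near $O_0$. The inequality follows from (2.1) and compactness of $\mathrm O(n)$.

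If $s<d(O)$, separation gives $w\in\mathbb R^n_{\ge0}$ with $s\sum w_i<w\cdot m$ whenever $c_m(O)\ne0$. The inequality then fails for $\lambda_i=\varepsilon^{w_i}$ as $\varepsilon\to0$. ∎

Both sides have the same degree when $s=2k/n$. Therefore $h=2k/n$ if and only if
$$\|\omega(B)\|\gtrsim|\det B|^{2k/n}\quad\text{for all }B\in\mathrm{GL}_n(\mathbb R).\tag{2.2}$$
This is semistability, because the infimum of $\sum_j\|H_j\|^2$ over the $\mathrm{SL}_k$-orbit of a tuple $H$ is $k\|H_1\wedge\dots\wedge H_k\|^{2/k}$.

**2.3. Knapp examples.** Let $\|B\|\le1$, and let $f_B$ be the indicator function of $B(c\mathbb B)$ for a small constant $c$. If $\|B^TQ_tB\|\le1$ and $|B^Tx|\le1$, the phase is small and $|Ef_B(x,t)|\gtrsim|\det B|$. Hence
$$\|Ef_B(\cdot,t)\|_b\gtrsim|\det B|^{\frac12-\frac1b}\|f_B\|_2\qquad\text{if }\|B^TQ_tB\|\le1.\tag{2.3}$$
These $t$ form an ellipsoid of volume $c_k\|\omega(B)\|^{-1}$.

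### 2.2. The noncommutative rank

The noncommutative rank is
$$\rho=n-\max_{V\subset\mathbb R^n}\Big(\dim V-\dim\sum_jQ_jV\Big).$$
We use the following known fact [FR, IQS]: there are $\ell\geq1$ and real $\ell\times \ell$ matrices $X_j$ such that $\sum Q_j\otimes X_j$ has rank $\rho \ell$.

For $R\geq1$, set $L_R(B)=\|B^TB\|+R\sum_j\|B^TQ_jB\|$.

**Lemma 2.4.**

1. *For all $B$, we have $|\det B|^{2/n}\lesssim R^{-\rho/n}L_R(B)$.*
2. *There is a $B_R$ with $\|B_R\|\le1$, $L_R(B_R)\le1$ and $|\det B_R|\approx R^{-\rho/2}$.*

*Proof.* (1) Let $s_1\le\dots\le s_n$ be the singular values of $B$, and let $L=L_R(B)$. The matrix $(B\otimes I)^T(\sum Q_j\otimes X_j)(B\otimes I)$ has norm $\lesssim L/R$. The $\rho\ell$-th exterior power of the middle factor is nonzero. That of $B\otimes I$ has least singular value $(s_1\cdots s_\rho)^\ell$. Hence $(s_1\cdots s_\rho)^2\lesssim(L/R)^\rho$. Also $s_i^2\le L$ for all $i$. Multiplying gives $|\det B|^2\lesssim R^{-\rho}L^n$.

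(2) Take a maximizing $V$, and let $W=(\sum Q_jV)^\perp$. Put $V_0=V\cap W$ and $V_1=V+W$. Then $\dim V_0+\dim V_1=2n-\rho$, and by symmetry $\langle Q_jV_0,V_1\rangle=0$.

Let $B_R$ act by $c$ on $V_0$, by $cR^{-1/2}$ on $V_1\cap V_0^\perp$, and by $cR^{-1}$ on $V_1^\perp$. For a small constant $c$ it has the stated properties. ∎

## 3. Quadratic manifolds: Gaussian aspects

### 3.1. Widths of Gaussians

For $S\in\mathrm{Sym}_n$, define the unitary operator
$$U_Sf(x)=\int e^{2\pi ix\cdot\xi+\pi i\langle S\xi,\xi\rangle}f(\xi)\,d\xi ,$$
so that $Ef(\cdot,t)=U_{Q_t}f$. Let $\mathfrak H$ be the set of complex symmetric matrices $Z=X+iY$ with $Y>0$. For $Z\in\mathfrak H$, set
$$g^Z(\xi)=(2^n\det Y)^{1/4}e^{\pi i\langle Z\xi,\xi\rangle},\qquad v(Z,S)=\frac{|\det(Z+S)|}{(\det Y)^{1/2}} .$$
Then $\|g^Z\|_2=1$. Gaussian integration gives
$$|U_Sg^Z(x)|=2^{n/4}v(Z,S)^{-1/2}e^{-\pi\langle Y'x,x\rangle},$$
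where $Y'=\operatorname{Im}(-(Z+S)^{-1})$ has determinant $v(Z,S)^{-2}$. Consequently
$$\|U_Sg^Z\|_1=2^{n/4}v(Z,S)^{1/2}.\tag{3.1}$$

Define $\pi_S\colon\mathbb R^{2n}\to\mathbb R^n$ by $\pi_S(y,\eta)=y-S\eta$. The next lemma replaces an arbitrary ellipsoid in phase space by a Gaussian.

**Lemma 3.1.** *For every positive definite $2n\times2n$ matrix $A$ with $\det A=1$, there is a $Z\in\mathfrak H$ such that*
$$\det(\pi_SA\pi_S^T)^{1/2}\ge v(Z,S)\qquad\text{for all }S\in\mathrm{Sym}_n.$$

*Proof.* By Williamson's theorem [Wi], $A=T\operatorname{diag}(D,D)T^T$ with $T$ symplectic and $D$ positive diagonal. Necessarily $\det D=1$.

Write $T=(T_{ij})$ in $n\times n$ blocks, and put $P_1=T_{11}+iT_{12}$ and $P_2=T_{21}+iT_{22}$. The symplectic relations imply that $P_2$ is invertible, that $Z=-P_1P_2^{-1}$ is symmetric, and that $\operatorname{Im}Z=(P_2P_2^*)^{-1}$.

Let $N=P_1-SP_2=-(Z+S)P_2$. Then $|\det N|=v(Z,S)$ and $\pi_SA\pi_S^T=\operatorname{Re}(NDN^*)$. For positive Hermitian $H$, concavity of $\log\det$ gives $\det\frac12(H+\bar H)\ge\det H$. Apply this to $H=NDN^*$. ∎

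### 3.2. Integrals of widths

For $Z=X+iY\in\mathfrak H$ and $S\in\mathrm{Sym}_n$, put
$$M=Y^{-1/2}(X+S)Y^{-1/2},\qquad B(Z,S)=Y^{-1/2}(I+M^2)^{-1/2}.$$
Then
$$|\det B(Z,S)|=v(Z,S)^{-1}.\tag{3.2}$$

**Lemma 3.2.** *Let $S_0,H_1,\dots,H_m\in\mathrm{Sym}_n$ and $Z\in\mathfrak H$, and write $B_t=B(Z,S_0+\sum t_jH_j)$. Then*
$$\int_{\mathbb R^m}\|B_t^TH_1B_t\wedge\dots\wedge B_t^TH_mB_t\|\,dt\le C(n,m).$$

*Proof.* Consider the map $\Psi(t)=(M+iI)^{-1}$, where $M$ is formed with $S=S_0+\sum t_jH_j$. We regard its target as a real Euclidean space. Write $\Psi=V(I+M^2)^{-1/2}$, where $V$ is unitary and commutes with $M$. Then
$$\partial_j\Psi=-V\,B_t^TH_jB_t\,V .$$
So the integrand is the $m$-dimensional Jacobian of $\Psi$. It is at most the sum of the absolute values of the $m\times m$ minors of $d\Psi$.

The real coordinates of $\Psi$ are rational functions of degree at most $2n$, with values in $[-1,1]$. By Bézout's theorem, any $m$ of them take a given value at no more than $(2n)^m$ nondegenerate points. The area formula bounds the integral of each minor by $2^m(2n)^m$. ∎

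For a tuple that is not well-curved, we must use the restriction on the support of $f$. We encode it by one auxiliary time, setting
$$\bar v(Z,t)=\max_{|\tau|\le2}v(Z,Q_t+\tau I).$$

**Proposition 3.3.**

1. *For every $Q$, $\ \sup_Z\int_{\mathbb R^k}\bar v(Z,t)^{-h}\,dt<\infty$.*
2. *If $Q$ is well-curved, $\ \sup_Z\int_{\mathbb R^k}v(Z,Q_t)^{-h}\,dt<\infty$.*
3. *If $0<\delta<1/n$, then $\int_{-2}^2v(Z,Q_t+\tau I)^{-\delta}\,d\tau\lesssim\bar v(Z,t)^{-\delta}$, uniformly in $Z$ and $t$.*

Part (2) is closely related to the testing conditions verified in [G3].

*Proof.* Part (2) follows from (2.2), (3.2) and Lemma 3.2.

For (1), write $B=B(Z,Q_t+\tau I)$. Lemma 3.2 with $m=1$ and $H_1=I$ gives $\int\|B^TB\|\,d\tau\le C(n,1)$ for each $t$. Thus $\|B\|\lesssim1$ on a set of $\tau\in[-1,1]$ of measure at least $1$. On this set, Lemma 2.2 gives
$$\bar v(Z,t)^{-h}\le|\det B|^h\lesssim\|\omega(B)\|.$$
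Therefore $\int\bar v(Z,t)^{-h}dt\lesssim\int_{-1}^1\int\|\omega(B)\|\,dt\,d\tau$, which is bounded by Lemma 3.2.

For (3), factor the polynomial $\tau\mapsto\det(Z+Q_t+\tau I)$ into $n$ linear factors. Since $n\delta<1$, each factor $l$ satisfies
$$\int_{-2}^2|l|^{-n\delta}\lesssim\big(\max_{[-2,2]}|l|\big)^{-n\delta}.$$
Now use Hölder's inequality, and the fact that the product of the maxima dominates the maximum of the product. ∎

## 4. Extension estimates via wave packets

In this section $q=2+\delta$ with $\delta>0$, and primes on exponents denote Hölder conjugates.

### 4.1. Recollections

We need the following case of Gressman's testing theorem.

**Theorem 4.1** ([G2, Theorem 1]). *Let $t\mapsto S_t$ be a linear map $\mathbb R^m\to\mathrm{Sym}_n$. Let $W\ge0$ be continuous on $\mathbb R^{2n}\times\mathbb R^m$, and let $1<p<\infty$. Then the operator*
$$\mathcal T\phi(z)=\int_{\mathbb R^m}\phi(t,\pi_{S_t}z)\,W(z,t)\,dt$$
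*maps $L^p(\mathbb R^{m+n})$ to $L^{2p}(\mathbb R^{2n})$ with norm at most*
$$C(n,m,p)\,\sup_{z}\ \sup_{A>0,\ \det A=1}\Big(\int W(z,t)^{p'}\det(\pi_{S_t}A\pi_{S_t}^T)^{-(p'-1)/2}\,dt\Big)^{1/p'}.$$

In the terminology of [G2], there is one incidence relation, of codimension $n$, with defining function $x-\pi_{S_t}z$. It has degree one in $z$, and its coarea measure is $dt$. The matrix $A$ is $\sum_i e_ie_i^T$, where $(e_i)$ is the unimodular testing basis. It will be essential that $W$ may depend on $z$.

For a function $\Phi$ on $\mathbb R^{2n}$ and $S\in\mathrm{Sym}_n$, define
$$\|\Phi\|_S=\big\|\Phi(x+S\eta,\eta)\big\|_{L^q_xL^{q'}_\eta}.$$

**Corollary 4.2.** *Let $w\ge0$ be continuous on $\mathbb R^{2n}\times\mathbb R^m$, and let $G\in L^2(\mathbb R^{2n})$. Then*
$$\int\big\|G\,w(\cdot,t)^{1/q}\big\|_{S_t}^q\,dt\ \lesssim\ \|G\|_2^q\ \sup_{z}\sup_{Z'\in\mathfrak H}\int w(z,t)\,v(Z',S_t)^{-\delta}\,dt .$$

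*Proof.* Take $p'=q-1$ and $W=w^{1/p'}$. The left side is $\|\mathcal T^*(|G|^{q'})\|_{p'}^{p'}$. We have $(2p)'=2/q'$, $q'p'=q$ and $p'-1=\delta$. The claim follows from Theorem 4.1 by duality, together with Lemma 3.1. ∎

### 4.2. Wave packets with a given window

Fix $Z\in\mathfrak H$. For $z=(y,\eta)$, put $g_z(\xi)=e^{-2\pi iy\cdot\xi}g^Z(\xi-\eta)$. By Plancherel's theorem, the coefficients $F(z)=\langle f,g_z\rangle$ satisfy
$$\|F\|_2=\|f\|_2,\qquad f=\int F(z)g_z\,dz.$$

**Lemma 4.3.** *Uniformly in $Z$ and $S$, for $\Phi\in L^2(\mathbb R^{2n})$,*
$$\Big\|U_S\int\Phi(z)g_z\,dz\Big\|_q^q\lesssim v(Z,S)^{\delta/2}\,\|\Phi\|_S^q .$$

*Proof.* View the function on the left as a linear image of $\widetilde\Phi(x,\eta)=\Phi(x+S\eta,\eta)$. This map has norm at most $1$ from $L^2$ to $L^2$.

A change of variable gives $|U_Sg_z(x)|=|U_Sg^Z(x-\pi_Sz)|$. By (3.1), the map therefore has norm at most $2^{n/4}v(Z,S)^{1/2}$ from $L^\infty_xL^1_\eta$ to $L^\infty$.

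Mixed-norm Riesz–Thorin interpolation [BP] gives norm $\lesssim v(Z,S)^{\frac12(1-\frac2q)}$ from $L^q_xL^{q'}_\eta$ to $L^q$. ∎

If $f$ is supported in $\mathbb B$ and $|\tau|\le2$, then $U_Sf$ is the convolution of $U_{S+\tau I}f$ with a kernel of bounded $L^1$ norm. Thus
$$\|U_Sf\|_q\lesssim\|U_{S+\tau I}f\|_q.\tag{4.1}$$

### 4.3. Adding one summand at a time

We let $E_0$ be the identity on scalars.

**Proposition 4.4.** *Let $J\ge2nh$, $\delta=2h/(J+1)$ and $\sigma_j=h-j\delta/2$. For $0\le j\le J$ and $f$ supported in $\mathbb B^j$,*
$$\sup_{Z\in\mathfrak H}\int_{\mathbb R^k}\|E_jf(\cdot,t)\|_q^q\ \bar v(Z,t)^{-\sigma_j}\,dt\lesssim\|f\|_2^q.\tag{4.2}$$
*If $Q$ is well-curved, the same holds for every $J\geq1$, with $v(Z,Q_t)$ in place of $\bar v(Z,t)$.*

*Proof.* The case $j=0$ is Proposition 3.3(1). Assume (4.2) for some $j<J$. Note that $\sigma_j\ge\delta$ and $\delta<1/n$. Fix $Z$, and let $f$ be supported in $\mathbb B^{j+1}$. By density we may assume that $f$ is smooth.

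*Step 1.* Expand $f$ in wave packets in its first variable only, with window $Z$:
$$F(z)(\xi')=\int f(\xi,\xi')\overline{g_z(\xi)}\,d\xi .$$
Each $F(z)$ is smooth and supported in $\mathbb B^j$, and $\int\|F(z)\|_2^2\,dz=\|f\|_2^2$. The function
$$N_t(z)=\|E_j(F(z))(\cdot,t)\|_q$$
is continuous in $(z,t)$.

Put $S_{t,\tau}=Q_t+\tau I$ with $|\tau|\le2$. Apply (4.1) and Lemma 4.3 in the first variable, with the remaining spatial variable $x'$ fixed. Then integrate in $x'$, using Minkowski's inequality and $q\ge q'$. This gives
$$\|E_{j+1}f(\cdot,t)\|_q^q\lesssim\bar v(Z,t)^{\delta/2}\,\|N_t\|_{S_{t,\tau}}^q .\tag{4.3}$$

*Step 2.* Choose a continuous $\chi$ with $\mathbf 1_{[-1,1]}\le\chi\le\mathbf 1_{[-2,2]}$. For $\varepsilon>0$, put
$$G(z)=\|F(z)\|_2+\varepsilon e^{-|z|^2},\qquad w(z,t,\tau)=\frac{N_t(z)^q}{G(z)^q}\ \bar v(Z,t)^{-(\sigma_j-\delta)}\chi(\tau).$$
The weight $w$ is continuous. Since $\sigma_{j+1}-\delta/2=\sigma_j-\delta$, inequality (4.3) and Corollary 4.2 yield
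$$\begin{aligned}
\int\|E_{j+1}f(\cdot,t)\|_q^q\,\bar v(Z,t)^{-\sigma_{j+1}}dt
&\lesssim\iint\big\|G\,w(\cdot,t,\tau)^{1/q}\big\|_{S_{t,\tau}}^q\,dt\,d\tau\\
&\lesssim\|G\|_2^q\ \sup_{z,Z'}\iint w(z,t,\tau)\,v(Z',S_{t,\tau})^{-\delta}\,dt\,d\tau .
\end{aligned}$$

*Step 3.* By Proposition 3.3(3), the last double integral is at most a constant times
$$\int\frac{N_t(z)^q}{G(z)^q}\ \bar v(Z,t)^{-(\sigma_j-\delta)}\,\bar v(Z',t)^{-\delta}\,dt
\ \le\ \int\frac{N_t(z)^q}{G(z)^q}\Big(\bar v(Z,t)^{-\sigma_j}+\bar v(Z',t)^{-\sigma_j}\Big)dt .$$
Apply the induction hypothesis to $F(z)$, once with $Z$ and once with $Z'$. The right side is then bounded uniformly in $z$, $Z$, $Z'$ and $\varepsilon$. Letting $\varepsilon\to0$ proves (4.2) for $j+1$.

If $Q$ is well-curved, start from Proposition 3.3(2) and omit $\tau$ and $\chi$ throughout. Proposition 3.3(3) is then unnecessary, and it was the only place where $\delta<1/n$ was used. ∎

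### 4.4. Proofs of the main results

*Proof of Theorem C.* Take $j=J$ in Proposition 4.4, so that $\sigma_J=\delta/2$, and take $Z=iRI$. For $|t|\le R$ we have $v(Z,Q_t)\le\bar v(Z,t)\lesssim R^{n/2}$. The weight in (4.2) is therefore $\gtrsim R^{-n\delta/4}$ on this ball. ∎

*Proof of Theorem A.* If (1.1) holds with index $s$, then (2.3) gives $|\det B|^s\lesssim\|\omega(B)\|$ for $\|B\|\le1$. Part (1) follows from Lemma 2.2.

For (2), let $\delta=2h/(J+1)$ and apply Theorem C to $f^{\otimes J}$:
$$\int_{|t|\le R}\|Ef(\cdot,t)\|_q^{Jq}\,dt\lesssim R^{n\delta/4}\|f\|_2^{Jq}.$$
Use Lemma A.1(1) with $a_0=Jq$, $b_0=q$ and $\gamma=n\delta/4$. It gives (1.1) for $b=q$ whenever
$$a\Big(\frac12-\frac1q\Big)>\frac{J\delta}2+\frac{n\delta}{2r}=h\cdot\frac{J+n/r}{J+1}.$$
Interpolation with the $L^\infty_tL^2_x$ bound gives all $2<b<q$ with the same indices. The right side tends to $h$ as $J\to\infty$. ∎

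*Proof of Theorem B.* Suppose $E_J$ is bounded into $L^q$. Testing on $f_B^{\otimes J}$ and using (2.3) gives $|\det B|^{J(q-2)/2}\lesssim\|\omega(B)\|$. Hence $J(q-2)/2\ge h$ by Lemma 2.2.

For the upper bound, note that the direct sum has minimal rank $Jr$. Theorem C and Lemma A.1(2) give
$$q_J\le2+\delta+\frac{n\delta}{Jr},\qquad\delta=\frac{2h}{J+1}.$$
This is the stated bound. The last assertion is the case $J=1$, $h=2k/n$. ∎

*Proof of Theorem D.* The lower bound is (2.3) for the matrix $B_R$ of Lemma 2.4(2). The upper bound is Plancherel's theorem when $q=2$, so by interpolation we may assume $\delta=2/n$.

Put $S_{t,\tau}=RQ_t+\tau I$. By (3.2) and Lemma 2.4(1),
$$v(Z',S_{t,\tau})^{-\delta}\lesssim R^{-\rho/n}L_R\big(B(Z',S_{t,\tau})\big).$$
Each of the $k+1$ terms of $L_R$ has bounded integral in the corresponding variable $t_j$ or $\tau$, by Lemma 3.2 with $m=1$. Therefore
$$\sup_{Z'}\int_{[-2,2]^{k+1}}v(Z',S_{t,\tau})^{-\delta}\,dt\,d\tau\lesssim R^{-\rho\delta/2}.$$

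Choose the window $Z=i(B_RB_R^T)^{-1}$. On $[-1,1]^{k+1}$,
$$v(Z,S_{t,\tau})=\frac{|\det(iI+B_R^TS_{t,\tau}B_R)|}{|\det B_R|}\lesssim R^{\rho/2}.$$
Now apply (4.1), Lemma 4.3 and Corollary 4.2. In the last, take $G(z)=\langle f,g_z\rangle$, and let $w$ be a continuous cutoff between the two cubes. We obtain
$$\int_{[-1,1]^k}\|Ef(\cdot,Rt)\|_q^q\,dt\lesssim R^{\rho\delta/4}R^{-\rho\delta/2}\|f\|_2^q .$$
Rescaling $t$ and taking $q$-th roots finishes the proof. ∎

## 5. Examples and further remarks

### 5.1. Examples

**Example 5.1.** Consider the forms $\xi_1^2$ and $\xi_1\xi_2$. In the standard coordinates the only exponent in (2.1) is $(3,1)$. In any coordinates, no exponent has an entry larger than $3$. Thus the sharp index is $h=3$, whereas $2k/n=2$.

**Example 5.2.** Suppose the $Q_j$ are orthonormal and $\sum Q_j^2$ is scalar. Differentiating (2.1) at $\lambda=(1,\dots,1)$ gives
$$\sum_mc_m(O)\,m=\tfrac{2k}{n}(1,\dots,1),\qquad\text{while}\quad\sum_mc_m(O)=1.$$
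So $Q$ is well-curved.

Up to a scalar, this applies to the cross product $(\xi,\xi')\mapsto\xi\times\xi'$ on $\mathbb R^3\times\mathbb R^3$. Here $n=6$, $k=3$ and $h=1$. Every nonzero $Q_t$ has rank $4$, so determinant criteria apply neither to $Q$ nor to its direct sums. Fourier decay gives $q_J\le2+3/J$, whereas Theorem B gives
$$2+\frac2J\le q_J\le2+\frac2J+\frac1{J(J+1)}.$$
By (2.2) and Lemma 2.4(2), we have $\rho=6$. The ordinary rank would therefore give the wrong exponent in Theorem D.

### 5.2. Remarks on the remaining loss

For a well-curved tuple, the power of $R$ in Theorem C is $k/(J+1)$. It is optimal, as one sees from $f_B^{\otimes J}$ with $B=cR^{-1/2}I$.

The loss is in the range of $q$. Corollary 4.2 tests Gaussians with exponent $\delta$, although the $q$-th power of the $L^q$ norm of a Gaussian is a multiple of $v^{-\delta/2}$. Proposition 4.4 pays the extra $\delta/2$ only once, whatever the number of summands. Removing this last payment for $J=1$ would give the expected Stein–Tomas exponent.

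## Appendix. A lemma on passing from local to global estimates

The following is the argument of Tomas [To], in the localized form introduced by Bourgain [Bo].

**Lemma A.1.** *Let $E$ be the extension operator of a tuple with minimal rank $r\ge1$. Let $2\le a_0<\infty$, $2<b_0<\infty$ and $\gamma\geq0$. Suppose that*
$$\int_{|t|\le R}\|Ef(\cdot,t)\|_{b_0}^{a_0}\,dt\lesssim R^\gamma\|f\|_2^{a_0}$$
*for all $R\geq1$ and all $f$ supported in a fixed neighbourhood of $0$. Then, for $f$ supported in any fixed bounded set:*

1. *Estimate* (1.1) *holds with $b=b_0$ whenever $(a-a_0)(\frac12-\frac1{b_0})>2\gamma/r$.*
2. *If $a_0=b_0$, it holds with $a=b$ whenever $b>b_0+4\gamma/r$.*

*Proof.* By parabolic rescaling it suffices to bound $Tf=E(\psi f)$, where $\psi$ is a smooth cutoff supported in the given neighbourhood and equal to $1$ near $0$. We have
$$TT^*F(t)=\int K_{t-t'}*F(t')\,dt'.$$
Convolution with $K_t$ is uniformly bounded on $L^2$. At least $r$ eigenvalues of $Q_t$ have size $\gtrsim|t|$, so $\|K_t\|_\infty\lesssim(1+|t|)^{-r/2}$.

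Take a smooth dyadic partition of unity $1=\sum_{R=2^j\ge1}\varphi_R(t)$, with $\|\widehat{\varphi_R}\|_1\lesssim1$. Let $T_R$ be obtained from $TT^*$ by inserting $\varphi_R(t-t')$.

Translating $t$ multiplies $f$ by a unimodular function, so the hypothesis holds on every cube of side $R$. For two such cubes $I,I'$, the operator $\mathbf 1_ITT^*\mathbf 1_{I'}$ has norm $\lesssim R^{2\gamma/a_0}$ from $L^{a_0'}L^{b_0'}$ to $L^{a_0}L^{b_0}$. Fourier expansion of $\varphi_R$ gives the same bound for $\mathbf 1_IT_R\mathbf 1_{I'}$. Each cube of a grid interacts with boundedly many others, and $a_0'\le a_0$. Hence
$$\|T_R\|_{L^{a_0'}L^{b_0'}\to L^{a_0}L^{b_0}}\lesssim R^{2\gamma/a_0}.$$
The kernel bounds give
$$\|T_R\|_{L^1L^{b_0'}\to L^\infty L^{b_0}}\lesssim R^{-r(\frac12-\frac1{b_0})},\qquad\|T_R\|_{L^1\to L^\infty}\lesssim R^{-r/2}.$$
Interpolating the first bound with these two gives, respectively, the exponents
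$$\frac1a\Big(2\gamma-(a-a_0)\,r\big(\tfrac12-\tfrac1{b_0}\big)\Big)\qquad\text{and}\qquad\frac1b\Big(2\gamma-(b-b_0)\frac r2\Big)$$
for $R$. They are negative under the hypotheses of (1) and (2), so the sum over $R$ converges. ∎
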